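\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\vr}{\varrho}
\newcommand{\vp}{\varphi}
\newcommand{\TT}{\mathbb{T}^2}
\newcommand{\Qp}{\mathbb{Q}_{phy}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\tj}{\tilde{\jmath}}
\newcommand{\QQ}{\nabla Q\odot\nabla Q}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1:}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
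\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Point defects through collisions]{Point defects in 2-D liquid crystal flows with singular potential: global dynamics through collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Beris--Edwards system for planar $Q$-tensors with the Ball--Majumdar potential, as the core size $\ve$ of the defects tends to zero. The initial energy is of order $|\log\ve|$, and the data need not be well prepared. First, we prove that the energy is quantized, and that the unbounded amount of energy released in a collision of defects is dissipated before it reaches macroscopic scales. Then we prove convergence for all time, through every collision, to a weak solution of the Ericksen--Leslie system with finitely many point defects carried by the fluid. In particular, a close pair of half-degree defects annihilates in a time bounded independently of $\ve$.
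\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background of the problem}
In the $Q$-tensor theory, a nematic liquid crystal is described by a symmetric traceless $3\times3$ matrix $Q$. The physical tensors, those with eigenvalues in $(-\frac13,\frac23)$, form a bounded convex set $\Qp$. Ball and Majumdar \cite{BM} derived from the Maier--Saupe theory a bulk energy which is finite only on this set:
\[
\mathfrak f_S(Q)=\psi(Q)-\frac\alpha2|Q|^2,\qquad
\psi(Q)=\sup_B\Big\{B:Q-\ln\int_{\mathbb S^2}e^{B:\mm\otimes\mm}\,d\mm\Big\}.
\]
We fix $\alpha>7.5$ and put $W=\mathfrak f_S-\min\mathfrak f_S$. The zeros of $W$ are the tensors $s_2(\nn\otimes\nn-\frac13I)$, $|\nn|=1$, where $s_2=s_2(\alpha)>0$.

Geng and Wang \cite{GW} constructed radial point defects of degree $\frac k2$ for this potential. They showed that in the plane these defects are stable exactly when $|k|=1$, as in the Landau--de Gennes theory \cite{INSZ2,INSZ3}. Their profiles are \emph{planar}, which means that $\ee_3$ is an eigenvector. Planar tensors are also the usual model for thin films \cite{BPP}. We write them as
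\[
Q=\frac1{\sqrt2}\begin{pmatrix}w_1&w_2&0\\ w_2&-w_1&0\\0&0&0\end{pmatrix}
+\frac v{\sqrt6}\begin{pmatrix}-1&0&0\\0&-1&0\\0&0&2\end{pmatrix},\qquad w=w_1+iw_2 .
\]
The directors $\nn=(\cos\frac\theta2,\sin\frac\theta2,0)$ correspond to the circle
\[
\cC=\{w=\rho_*e^{i\theta},\ v=v_*\},\qquad \rho_*=s_2/\sqrt2,\quad v_*=-s_2/\sqrt6 .
\]
Thus a defect of degree $\frac d2$ is a vortex of $w$ of degree $d$. If its core has size $\ve$, its energy is about $\kappa d^2|\log\ve|$, where $\kappa=\pi\rho_*^2$.

The static theory selects the defects that can be observed. In a sample these defects move, set the fluid in motion, and collide. The standard model for this process is the Beris--Edwards system \cite{BE}, which we consider on $\TT=\mathbb R^2/\mathbb Z^2$:
\begin{equation}\label{BE}
\left\{\begin{aligned}
&\pa_tQ+u\cdot\nabla Q=H+S(\nabla u,Q),\qquad H=\Delta Q-\ve^{-2}\nabla W(Q),\\
&\pa_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+\dv\big(\sigma(Q,H)-\QQ\big),\qquad \dv u=0 .
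\end{aligned}\right.
\end{equation}
Here $u=(u_1,u_2)$, $\nu>0$ and $(\QQ)_{il}=\pa_iQ:\pa_lQ$. Let $A_u,\Omega_u$ be the symmetric and antisymmetric parts of $\nabla u$, completed by zeros to $3\times3$ matrices. With $P=Q+\frac13I$ and an arbitrary alignment parameter $\xi\in\mathbb R$,
\begin{align*}
S&=(\xi A_u+\Omega_u)P+P(\xi A_u-\Omega_u)-2\xi(Q:A_u)P,\\
\sigma&=QH-HQ-\xi(PH+HP)+2\xi(Q:H)P.
\end{align*}
Only the upper $2\times2$ block of $\sigma$ enters \eqref{BE}. The system preserves planar tensors, and it has the energy law
\begin{equation}\label{energy}
\cE_\ve(t)+\int_0^tD_\ve\,d\tau=\cE_\ve(0),
\end{equation}
where
\[
\cE_\ve=\int_{\TT}\Big(\frac{|u|^2}2+e_\ve\Big),\qquad e_\ve=\frac{|\nabla Q|^2}2+\frac{W(Q)}{\ve^2},\qquad D_\ve=\int_{\TT}\big(\nu|\nabla u|^2+|H|^2\big).
\]
By a \emph{solution} we mean a pair $u\in C_tL^2\cap L^2_{t,loc}H^1$, $Q\in C_tH^1\cap L^2_{t,loc}H^2$, with $Q$ planar and physical almost everywhere, which satisfies \eqref{BE} and \eqref{energy} for all $t\ge0$. Solutions exist for all planar data of finite energy; see \cite{Wi} and the Appendix.

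When the energy stays bounded as $\ve\to0$, the limit of the Beris--Edwards system is the Ericksen--Leslie system. This is known for smooth solutions \cite{WZZ} and for two-dimensional weak solutions \cite{XZ}; see \cite{Ko} for the simplified model of Lin and Liu \cite{LL}. Bounded energy excludes defects. For flows with defects, Gan, Hu and Lin \cite{GHL} obtained a motion law in a modified Lin--Liu model with an averaged velocity field. Formal and numerical work \cite{KLM,TS,TDY} indicates that the flow strongly affects both the motion and the annihilation of defects.

Much more is known in the absence of a fluid. For the Ginzburg--Landau heat flow, vortices move on the time scale $|\log\ve|$. Lin \cite{Lin} and Jerrard and Soner \cite{JS} described the motion up to the first collision. Bethuel, Orlandi and Smets \cite{BOS1,BOS2} and Serfaty \cite{Se} continued it through collisions.

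The aim of this paper is a theory of the latter kind for \eqref{BE}. The fluid creates an obstacle which the heat flow does not have. When two half-degree defects annihilate, they release the energy $2\kappa|\log\ve|$. The energy law allows this energy to become a large-scale flow of size $|\log\ve|^{1/2}$. Such a flow could last for a time of order $\log|\log\ve|$, and then there would be no limit after the first collision. We prove that this does not happen.

\subsection{Main results}
Let $(u_\ve,Q_\ve)$ be a family of solutions. We assume that for some $M_0$,
\begin{equation}\label{data}
\cE_\ve(0)\le M_0|\log\ve|,\quad
\|u_\ve(0)\|_{L^{2,\infty}}+\|\nabla Q_\ve(0)\|_{L^{2,\infty}}\le M_0,\quad
\dist(Q_\ve(0),\cC)\to0\ \text{in }L^1 .
\end{equation}
The weak $L^2$ bound expresses the usual behavior $|\nabla Q|\sim1/r$ around a defect. The defects may have any degrees and may be arbitrarily close to each other. Nothing is assumed about their core profiles, and the energy need not be close to the minimal one.

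With $a\times b=a_1b_2-a_2b_1$, define the current
\[
j(w)=\rho_*^{-2}\,w\times\nabla w ,
\]
which equals $\nabla\theta$ for $\cC$-valued maps. Let $\cK$ be the orthogonal projection onto curl-free fields, constants included. Then $U_\ve=\cK j(w_\ve)$ is the part of the phase gradient that is not generated by the defects. Our first theorem bounds the flow and this field independently of $\ve$.

\begin{theorem}\label{thm:bound}
Assume \eqref{data} and let $T>0$. There is $M_*=M_*(T,M_0,\alpha,\nu,\xi)$ such that, for all small $\ve$ and all $M\ge M_*$,
\[
\Big|\Big\{t\le T:\ \dist\big(\cE_\ve(t),\kappa|\log\ve|\,\mathbb Z\big)+\|u_\ve(t)\|_{L^2}^2+\|U_\ve(t)\|_{L^2}^2>M\Big\}\Big|\le\exp(-M^{2/3}).
\]
\end{theorem}

Hence the energy descends a staircase with steps in $\kappa|\log\ve|\,\mathbb Z$, and in the limit each drop takes no time. This leads to convergence for all time. Below, $f_\ell$ denotes the convolution of $f$ in $x$ with a standard radial mollifier supported in $B(0,\ell)$.

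\begin{theorem}\label{thm:limit}
Assume \eqref{data}. Every sequence $\ve\to0$ has a subsequence along which, for all $T>0$ and $1<p<2$,
\begin{gather*}
(u_\ve,Q_\ve)\to(u,Q)\quad\text{in }L^2(\TT\times(0,T))\text{ and in }C([0,T];H^{-4}),\\
(\nabla u_\ve,H_\ve)\rightharpoonup(\nabla u,H)\quad\text{in }L^p(0,T;L^2).
\end{gather*}
Moreover, the following statements hold.
\begin{enumerate}
\item There is a nonincreasing integer-valued function $k(t)\in[0,M_0/\kappa]$ such that, on every compact interval in $(0,\infty)$ containing no jump of $k$, both $\cE_\ve(t)-\kappa k(t)|\log\ve|$ and $\int D_\ve\,dt$ are bounded.
\item For a.e.\ $t$, the map $Q(t)$ is $\cC$-valued and is $H^2_{loc}$ outside finitely many points $a_i(t)$. These are defects of degrees $\frac12d_i(t)\ne0$, and
\[
\curl j(w)=2\pi\sum_id_i\delta_{a_i},\qquad \sum_id_i=0,\qquad \sum_id_i^2=k(t).
\]
\item On all of $\TT\times(0,\infty)$, in the sense of distributions, $\dv u=0$ and
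\begin{equation}\label{EL}
\left\{\begin{aligned}
&\pa_tQ+u\cdot\nabla Q=H+S(\nabla u,Q),\qquad \rho_*^2\dv j(w)=w\times H_w,\\
&\pa_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+\dv\big(\sigma(Q,H)-\mathrm{p.v.}\,\QQ\big).
\end{aligned}\right.
\end{equation}
Here $H_w$ is the $w$-component of $H$. The principal value is taken by removing small discs centered at the defects, against divergence-free test fields.
\item The defects are carried by the fluid: for $\zeta\in C^\infty(\TT)$ and a.e.\ $s<t$,
\[
\sum_id_i(t)\zeta(a_i(t))-\sum_id_i(s)\zeta(a_i(s))=\lim_{\ell\to0}\int_s^t\sum_id_i\,(u_\ell\cdot\nabla\zeta)(a_i(\tau),\tau)\,d\tau .
\]
\end{enumerate}
\end{theorem}

Eliminating $H$ from \eqref{EL} gives the full Ericksen--Leslie system for the director $\nn$, with the Leslie coefficients found in \cite{WZZ}. The equations hold across the defects and across the collision times. In particular, a collision gives no impulse to the fluid. The last theorem shows that collisions do occur on this time scale.

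\begin{theorem}\label{thm:annih}
There is $A_0=A_0(M_0,\alpha,\nu,\xi)$ with the following property. If \eqref{data} holds and $\cE_\ve(0)\le2\kappa|\log\ve|-A$ with $A\ge A_0$, then
\[
\limsup_{\ve\to0}\cE_\ve(t)<\infty\qquad\text{for every }t>\exp(-\sqrt A).
\]
After that time, no limit in Theorem \ref{thm:limit} has defects.
\end{theorem}

\begin{remark}
Take $u_\ve(0)=0$ and a standard pair of defects of degrees $\pm\frac12$ at a small distance $d$. Then \eqref{data} holds with $M_0$ independent of $d$, and $A=2\kappa\log\frac1d-O(1)$. The pair therefore disappears in a time which is uniform in $\ve$ and tends to zero with $d$. For the Ginzburg--Landau heat flow the corresponding time is of order $d^2|\log\ve|$.
\end{remark}

\begin{remark}
The proofs use only \eqref{energy}, the boundedness of $Q$, the bounds $|S|\le C|\nabla u|$ and $|\sigma|\le C|H|$, and properties (W1)--(W3) below. They apply equally to the Lin--Liu system \cite{LL} with a two-component director $|w|\le1$, where $S=\sigma=0$ and $W=\frac14(1-|w|^2)^2$. We do not treat non-planar tensors, and we do not claim uniqueness for \eqref{EL}.
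\end{remark}

The static estimates of Section \ref{sec:core} adapt arguments from Ginzburg--Landau theory \cite{BBH,CM,Se}. The principle that a cluster of vortices is short-lived unless $(\sum d_i)^2=\sum d_i^2$ comes from \cite{BOS2,Se}. There are two new difficulties. First, the elastic dissipation controls the force on a defect only up to a factor $|\log\ve|^{1/2}$. In Section \ref{sec:balance} we remove this factor by testing the momentum equation on short time windows, with an induction on the size of the cluster. Second, the released energy might cascade to large scales. In Section \ref{sec:cascade} we use a frequency cutoff, in the spirit of Schonbek's Fourier splitting \cite{Sc}, whose motion is driven by the dissipation itself. It shows that an excess energy $M$ can cross only $O(M^{0.7})$ octaves. This improves a bound $M$ to $M^{0.95}$, and iteration leads from $|\log\ve|$ to a constant.

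\section{Preliminary analysis for the singular potential and the defect cores}\label{sec:core}
From now on \eqref{data} is in force and $\ve$ is small. We drop the index $\ve$ until Section \ref{sec:limit}. We write $L=|\log\ve|$ and $\|\cdot\|=\|\cdot\|_{L^2(\TT)}$. The constants $C,c>0$ depend only on $M_0,\alpha,\nu,\xi$, unless stated otherwise. The Green function $G$ satisfies $\Delta G=\delta_0-1$, and $G-\frac1{2\pi}\log|x|$ is smooth near $0$.

\subsection{Properties of the potential}
We use the following known facts \cite{BM,LWZ,WZZ1}; see also \cite[Section 2]{GW}.
\begin{itemize}
\item[(W1)] $\psi$ is convex, is smooth in $\Qp$, tends to $+\infty$ at $\pa\Qp$, and $\nabla\psi(0)=0$.
\item[(W2)] Among planar tensors, $W$ vanishes only on $\cC$ and at $Q_h=s_2(\ee_3\otimes\ee_3-\frac13I)$.
\item[(W3)] On planar tensors, $W$ is a function of $y=(|w|-\rho_*,v-v_*)$. Its Hessian in $y$ is positive definite at $y=0$.
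\end{itemize}
Since $Q$ is bounded, the first equation of \eqref{BE} reads
\begin{equation}\label{transport}
\pa_tQ+\dv(uQ)=\dot Q,\qquad \|\dot Q\|\le C\sqrt D .
\end{equation}
We call a time $t$ \emph{regular} if $Q(t)\in H^2$ and $D(t)\le1/\ve$. By \eqref{energy}, the other times have measure at most $C\ve L$. Put
\[
Y(t)=1+\tfrac12\|u\|^2+\tfrac12\rho_*^2\|U\|^2\quad\text{if $t$ is regular},\qquad Y(t)=L\quad\text{otherwise}.
\]
In both cases $\|u\|^2+\|U\|^2\le CY\le CL$. At a regular time, $\rho_*^2\dv U=w\times H_w$ by (W3). Hence
\begin{equation}\label{U}
\|\nabla U\|\le C\sqrt D,\qquad \|U\|_{L^4}^4\le CY(Y+D)\le CL/\ve .
\end{equation}
By convexity of $\psi$, the chain rule holds for $W(Q)$. So the stress $\mathbf T=\QQ-eI$ satisfies
\begin{equation}\label{stress}
\dv\mathbf T=H:\nabla Q,\qquad \tr\mathbf T=-2W/\ve^2 .
\end{equation}

\subsection{Structure of the solution at a regular time}
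\begin{proposition}\label{prop:core}
There is $\beta>0$ such that the following holds at every regular time. There are $J\le C$ disjoint discs $B_i=B(a_i,r_0)$ with $r_0\le C\ve$, called cores, integers $d_i$, and a function $\mu$ supported in the cores, with
\[
\int_{B_i}\mu=2\pi d_i,\qquad \|\mu\|_{L^1}\le C,\qquad \int_{B_i}W\ge c\ve^2 .
\]
Put $V=\nabla^\perp G*\mu$ and $\vr=\ve+\dist(\cdot,\{a_i\})$, with $\vr=1$ if $J=0$. Then $|V|\le C/\vr$, and there is a function $R\ge0$ with $\int(\vr/\ve)^\beta R\le C$ such that
\begin{gather}
|j-V-U|^2\le CR,\qquad e\le C(|V|^2+|U|^2+R),\label{dec1}\\
\big|\QQ-\rho_*^2(V+U)\otimes(V+U)\big|\le C(R+\sqrt R\,|U|),\label{dec2}\\
\Big|\int(\curl j-\mu)\zeta\Big|\le C\ve L\|\nabla\zeta\|_{L^\infty}\qquad\text{for all }\zeta\in C^1(\TT),\label{dec3}\\
\cE=\kappa\sum_{i,l}d_id_l\log\frac1{\max(|a_i-a_l|,\ve)}+Y+O(\sqrt Y).\label{dec4}
\end{gather}
\end{proposition}

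\begin{proof}
\step1 Estimates at scale $\ve$.
After rescaling by $\ve$, the function $\Delta Q-\nabla\psi(Q)$ is bounded in $L^2$ on each unit disc. Test it with $\chi^2Q$, where $\chi$ is a cutoff, and then with second difference quotients of $Q$. By (W1), the terms containing $\nabla\psi$ have a favorable sign. So the rescaled map is locally bounded in $H^2$. In the original variables, $Q$ is uniformly H\"older continuous at scale $\ve$, and
\begin{equation}\label{local}
\|\nabla Q\|_{L^p(B(x,\ve))}\le C_p\ve^{2/p-1},\qquad p<\infty .
\end{equation}

\step2 The cores.
Let $\eta>0$ be a small constant, to be fixed in Step 3. Call $x$ \emph{bad} if $\dist(Q(x),\cC\cup\{Q_h\})>\eta$. By Step 1, $\int_{B(x,\ve)}W\ge c\ve^2$ at every bad point. Testing \eqref{stress} with the dilation field gives, for $r\le\ve^{2/3}$,
\begin{equation}\label{poho}
\frac2{\ve^2}\int_{B(x,r)}W\le r\int_{\pa B(x,r)}e+r\|H\|\|\nabla Q\|=r\int_{\pa B(x,r)}e+o(1).
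\end{equation}
Integrating in $dr/r$, we see that $B(x,\ve^{4/5}/2)$ contains energy at least $cL$ if $x$ is bad. Thus a maximal $\ve^{4/5}$-separated family of bad points has at most $C$ elements. Around each of them there is a radius $r\in(2\ve^{4/5},\ve^{2/3})$ with $r\int_{\pa B_r}e\le C$. By \eqref{poho}, $\int W\le C\ve^2$ on these discs. So there are at most $C$ disjoint discs of radius $\ve$ centered at bad points.

Enlarge the radius a bounded number of times, discarding points that are too close to others. This gives bad points $a_1,\dots,a_J$ and $r_0\in[2\ve,C\ve]$ such that $|a_i-a_l|\ge4r_0$ for $i\neq l$, and the discs $B(a_i,r_0/2)$ cover the bad set. We choose the points from a countable dense set by a fixed rule, so that they are measurable in $t$.

Outside these discs, $Q$ stays within $\eta$ of one of the two wells. This well is $\cC$. Indeed, let $0\le\phi\le1$ be smooth, with $\phi=0$ near $\cC$ and $\phi=1$ near $Q_h$. At all times,
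\[
\int|\nabla\phi(Q)|\le C\int\sqrt W|\nabla Q|\le C\ve L,\qquad \int\phi(Q)(1-\phi(Q))\le C\ve^2L .
\]
Hence the mean of $\phi(Q)$ is within $C\ve L$ of $0$ or $1$. It is continuous in time, and it is initially close to $0$ by \eqref{data}.

\step3 A weighted estimate.
Put
\[
\tj=\frac{w\times\nabla w}{\max(|w|,\rho_*/2)^2},\qquad \mu=\curl\tj .
\]
Outside the discs $B(a_i,r_0/2)$ we have $\tj=\nabla\theta$. So $\mu$ is supported in the cores, and $\int_{B_i}\mu=2\pi d_i$, where $d_i$ is the degree of $w$. Since $|\mu|\le C|\nabla w|^2$, estimate \eqref{local} gives
\begin{equation}\label{mu}
\|\mu\|_{L^1}\le C,\qquad\|\mu\|_{L^4}\le C\ve^{-3/2},\qquad |V|\le C/\vr .
\end{equation}
The Hodge decomposition of $\tj$ is
\begin{equation}\label{hodge}
\tj=V+U+g,\qquad g=\cK(\tj-j).
\end{equation}
Let $c_4$ be the norm of $\cK$ on $L^4$. Fix $\eta$ so small that, outside the discs $B(a_i,r_0/2)$,
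\[
|j-\tj|\le\frac{|\tj|}{4c_4},\qquad y\cdot\pa_yW\ge c|y|^2,\qquad W\le C|y|^2 .
\]
The function $\vr$ is the minimum of at most $C$ weights $\ve+|x-a_i|$. It is therefore an $A_2$ weight with bounded constant. So $\cK$ is bounded on $L^2(\vr^\gamma)$ and $L^4(\vr^\gamma)$ for $0\le\gamma\le1$ \cite[Chapter V]{St}. By interpolation with change of weight \cite[Chapter 5]{BL}, its norm on $L^4(\vr^\gamma)$ is at most $2c_4$ when $\gamma$ is small.

Let $\Theta=(\vr/\ve)^\gamma$. Take the $L^4(\Theta)$ norm in \eqref{hodge} and absorb $g$. By \eqref{U}, \eqref{local} and \eqref{mu},
\[
\ve^2\int\Theta|\tj|^4\le C+C\ve^2\int\Theta\big(\vr^{-4}+|U|^4\big)\le C .
\]
Outside the discs $B(a_i,r_0/2)$,
\[
-\Delta y+\ve^{-2}\pa_yW=O(|\tj|^2+|H|).
\]
Multiply by $\chi^2\Theta y$, where $\chi$ vanishes on these discs and equals $1$ outside the cores. Since $|\nabla\Theta|\le\gamma\Theta/\ve$, the term containing $\nabla\Theta$ is absorbed for small $\gamma$. The term containing $\nabla\chi$ is bounded by \eqref{local}. Thus
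\[
\int\chi^2\Theta\big(|\nabla y|^2+\ve^{-2}|y|^2\big)\le C+C\ve^2\int\Theta\big(|\tj|^4+|H|^2\big)\le C .
\]

\step4 Completing the proof.
Let $R_0=|\nabla y|^2+\ve^{-2}|y|^2+\ve^2|\tj|^4$ outside the cores, and $R_0=e+\ve^{-2}$ inside. Steps 2 and 3 give $\int\Theta R_0\le C$. Since $|y||\tj|^2\le R_0$ outside the cores,
\[
|j-\tj|^2+\ve^{-2}W+\big|\QQ-\rho_*^2\,\tj\otimes\tj\big|\le CR_0 .
\]
In particular $\int\Theta|g|^2\le C$. Also
\[
\int\Theta^{1/4}|g||V|\le C\Big(\int\Theta^{-1/2}\vr^{-2}\Big)^{1/2}\le C .
\]
Hence \eqref{dec1} and \eqref{dec2} hold with $R=R_0+|g|^2+|g||V|$ and $\beta=\gamma/4$. Outside the cores $|j-\tj|\le C|y||\tj|$, so $\|j-\tj\|_{L^1}\le C\ve L$, which gives \eqref{dec3}. Finally,
\[
\int e=\tfrac12\rho_*^2\big(\|V\|^2+\|U+g\|^2\big)+O(1),\qquad \|V\|^2=-\iint G(x-x')\mu(x)\mu(x').
\]
Together with \eqref{mu}, this yields \eqref{dec4}.
\end{proof}

The next lemma collects some consequences. The symmetrization in part (2) is the one used by Delort \cite{De} for the Euler equations.

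\begin{lemma}\label{lem:cons}
At a regular time the following hold.
\begin{enumerate}
\item For $0<\ell\le\frac12$ and bounded $f$, with $Y^{(\ell)}=Y+\log\frac1\ell$,
\[
\|w-w_\ell\|+\ell\|\nabla w_\ell\|\le C\ell\sqrt{Y^{(\ell)}},\qquad
\int|f||\nabla w|\le C\big(\|f\|\sqrt{Y^{(\ell)}}+\ell\|f\|_{L^\infty}\big).
\]
\item For every divergence-free $\vp\in C^1$,
\begin{equation}\label{delort}
\int V\otimes V:\nabla\vp=\frac12\iint\big(\vp(x)-\vp(x')\big)\cdot\nabla G(x-x')\,\mu(x)\mu(x').
\end{equation}
Consequently,
\begin{equation}\label{sbound}
\Big|\int\QQ:\nabla\vp\Big|\le C\|\nabla\vp\|_{L^\infty}\Big(1+\int_{\operatorname{supp}\nabla\vp}\big(|U|^2+|U|/\vr\big)\Big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{dec1}, $|\nabla w|\le C(\vr^{-1}+|U|+\sqrt R)$. Hence $\int_{\{\vr\ge\ell\}}|\nabla w|^2\le CY^{(\ell)}$. The set $\{\vr\le3\ell\}$ has area at most $C\ell^2$, and the integral of $\vr^{-1}$ over it is at most $C\ell$. It follows that $\|w(\cdot+h)-w\|^2\le C\ell^2Y^{(\ell)}$ for $|h|\le\ell$, and part (1) follows.

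For part (2), write $V=\nabla^\perp\Psi$ with $\Psi=G*\mu$. Since $\dv\vp=0$,
\[
\int V\otimes V:\nabla\vp=-\int\nabla\Psi\otimes\nabla\Psi:\nabla\vp=\int\mu\,\nabla\Psi\cdot\vp .
\]
As $\nabla G$ is odd, this is \eqref{delort}. The kernel in \eqref{delort} is bounded by $C\|\nabla\vp\|_{L^\infty}$, so \eqref{dec2} gives \eqref{sbound}.
\end{proof}

We will also use the algebraic identity
\begin{equation}\label{chord}
\rho_*^2\big(j(w)-j(w')\big)=(w-w')\times\nabla(w+w')+\nabla\big(w'\times(w-w')\big).
\end{equation}

\section{Balance of clusters of defects}\label{sec:balance}
In this section we show that, at most times, tight clusters of defects are in equilibrium. This forces the logarithmic part of the energy to be an integer multiple of $\kappa L$.

\subsection{Clusters and their elastic stress}
Fix $\omega\in(0,\frac12]$. We will choose in turn a large $\Gamma$, a large $K$ and a small $\delta_0$, all depending on $\omega$. Constants $C_\omega$ may depend on these choices, and $\ve$ is small depending on $\omega$.

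At a regular time, call $r$ a \emph{gap radius} if no distance $|a_i-a_l|$ lies in $[r/\Gamma,\Gamma r]$. The other radii have measure at most $C\log\Gamma$ with respect to $dr/r$. Hence there is $\Gamma_1=\Gamma_1(\Gamma)$ such that every interval $[r,\Gamma_1r]$ contains a gap radius. At a gap radius, the points $a_i$ split into \emph{$r$-clusters}. These have diameter less than $r/\Gamma$ and mutual distance greater than $\Gamma r$. The \emph{charge} of a cluster is the sum of its degrees $d_i$.

Let $r\le r'\le\Gamma_1^2r$ be gap radii. Consider an $r'$-cluster made of $r$-clusters with charges $q_i$, and let $b_i$ be the first point of the $i$-th one. Put
\[
\Xi=\sum_{i\ne l}q_iq_l\,\frac{(b_i-b_l)\otimes(b_i-b_l)}{|b_i-b_l|^2},\qquad\text{so that}\quad \tr\Xi=\Big(\sum_iq_i\Big)^2-\sum_iq_i^2 .
\]
We say that the time is \emph{unbalanced at scale $r$} if $|\Xi|\ge\omega$ for some such $r'$ and some such cluster. Define
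\[
\delta(t)=\min\big(\delta_0,\ \inf\{r\ge K\ve:\ t\text{ is unbalanced at scale }r\}\big).
\]
If $|\Xi|<\omega$, the integer $\tr\Xi$ vanishes. Any two gap radii are joined by a chain of gap radii with consecutive ratios at most $\Gamma_1^2$. Therefore the sum of the squared charges of the $r$-clusters takes the same value $k_0(t)$ at all gap radii $r\in[K\ve,\delta(t))$. The sum in \eqref{dec4} equals
\[
\int_\ve^1\Big(\sum_{|a_i-a_l|\le r}d_id_l\Big)\frac{dr}r ,
\]
and at a gap radius the integrand is the sum of the squared charges. Thus
\begin{equation}\label{level}
\cE(t)=\kappa k_0(t)L+Y(t)+O\Big(\sqrt{Y(t)}+C_\omega\log\frac1{\delta(t)}\Big).
\end{equation}

Suppose that a time $s$ is unbalanced at a scale $r\in[K\ve,\delta_0]$, with $r',b_i,q_i,\Xi$ as above. By cutting off linear stream functions, we find a smooth divergence-free field $\vp$, supported in $\bigcup_iB(b_i,2r)$, such that
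\begin{equation}\label{test}
\vp=\frac{\Xi}{|\Xi|}(b_i-b_1)\ \text{ on }B(b_i,r),\qquad |\vp|\le C_\omega r,\qquad|\nabla\vp|\le C_\omega .
\end{equation}
Put $\Phi(t)=\int\QQ(t):\nabla\vp$ and $X(t)=r^{1/2}\|U(t)\|_{L^4}$.

\begin{lemma}\label{lem:force}
At every regular time, $|\Phi|\le C_\omega(1+X^2)$. Suppose in addition that each point $a_l(t)$ is within $r/\Gamma$ of some $a_{l'}(s)$, and that the total degree in $B(b_i,r)$ at time $t$ is $q_i$ for each $i$. Then
\[
\Phi(t)\ge\tfrac12\kappa\omega-C_\omega\big(X(t)+X(t)^2\big).
\]
\end{lemma}

\begin{proof}
On the support of $\vp$, the integral of $|U|^2+|U|/\vr$ is at most $C(X+X^2)$. So the first assertion follows from \eqref{sbound}.

For the second, take $K$ so large that $r_0\le r/\Gamma$. Then every point of $\operatorname{supp}\mu(t)$ is either within $3r/\Gamma$ of some $b_i$, or at distance at least $\Gamma r'/2$ from all of them. We evaluate the kernel in \eqref{delort}.
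\begin{itemize}
\item It vanishes if both points are near the same $b_i$, or if both are far.
\item It is $O(1/\Gamma)$ if exactly one point is far, because $|b_i-b_1|\le r'/\Gamma$.
\item If the points are near $b_i$ and $b_l$ with $i\ne l$, it equals
\[
\frac{\Xi(b_i-b_l)\cdot(b_i-b_l)}{2\pi|\Xi|\,|b_i-b_l|^2}+O(1/\Gamma+C_\omega r).
\]
\end{itemize}
The constants in $O(1/\Gamma)$ do not depend on $\Gamma$. Since $\vr\ge r/2$ on $\operatorname{supp}\nabla\vp$, the integral of $R$ there is at most $CK^{-\beta}$. By \eqref{dec2},
\[
\Phi(t)=\kappa|\Xi|+O\big(\Gamma^{-1}+C(\Gamma)(K^{-\beta}+\delta_0+X+X^2)\big).
\]
It remains to choose $\Gamma$, $K$ and $\delta_0$, in this order.
\end{proof}

\begin{lemma}\label{lem:static}
At every regular time, $\delta(t)\ge\ve^{2/3}$. Moreover, every cluster at a gap radius in $[K\ve,\delta(t))$ has nonzero charge.
\end{lemma}

\begin{proof}
Suppose that $t$ is unbalanced at a scale $r\in[K\ve,\ve^{2/3}]$. By \eqref{U}, $X=o(1)$. So Lemma \ref{lem:force} with $s=t$ gives $\Phi\ge\kappa\omega/4$. But \eqref{stress} gives $|\Phi|\le C_\omega r\|H\|\|\nabla Q\|=o(1)$, a contradiction.

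Below $\delta(t)$, the squared charge of a cluster is the sum of the squared charges of its subclusters. So it suffices to prove the second assertion at gap radii $r\in[K\ve,\Gamma_1K\ve]$. Suppose that an $r$-cluster containing the point $b$ has charge zero. On the annulus $B(b,2r)\setminus B(b,r)$ we then have $|V|\le C/(\Gamma r)+C$. By \eqref{dec1}, the energy of this annulus is at most $C(\Gamma^{-2}+K^{-\beta})+o(1)$. Test \eqref{stress} with $\chi(x)(x-b)$, where $\chi$ cuts off on the annulus. We obtain
\[
c\le\frac2{\ve^2}\int_{B(b,r)}W\le C(\Gamma^{-2}+K^{-\beta})+o(1).
\]
This is impossible when $\Gamma$ and $K$ are large.
\end{proof}

\subsection{Unbalanced clusters are short-lived}
The argument just used loses a factor $\|\nabla Q\|\sim\sqrt L$. It therefore says nothing at scales independent of $\ve$. At those scales we use the momentum equation instead.

\begin{proposition}\label{prop:balance}
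For every bounded time interval $I$ and every $\delta\le\delta_0$,
\[
h(\delta):=\big|\{t\in I\text{ regular}:\ \delta(t)<\delta\}\big|\le C_\omega\,\delta^{0.01}\Big(1+\int_I(Y+D)\,dt\Big).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:static}, $h(\delta)=0$ for $\delta\le\ve^{2/3}$. For larger $\delta$ we will prove
\begin{equation}\label{rec}
h(\delta)\le2\delta^{0.01}\Big(1+\int_I(Y+D)\Big)+C_\omega h(\delta^{1.01}).
\end{equation}
This suffices by iteration, because $\sum_nC_\omega^n\delta^{0.01\cdot1.01^n}\le2\delta^{0.01}$ for small $\delta$. Throughout the proof $\delta$ is small depending on $\omega$; the remaining values are covered by increasing $C_\omega$.

\step1 Choice of a time window.
Let $\tau=\delta^{5/2}$, and let $c_1=c_1(\omega)$ be small. By Fubini's theorem and Chebyshev's inequality, \eqref{rec} follows if no regular time $s$ has all of these properties:
\begin{itemize}
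\item $\delta^{1.01}\le\delta(s)<\delta$, $\ Y(s)\le\delta^{-0.01}$, and $I_s=[s,s+\tau]\subset I$;
\item $\int_{I_s}(Y+D)\le\tau\delta^{-0.01}$;
\item the regular times in $I_s$ with $\delta(t)<\delta^{1.01}$ have measure at most $c_1\tau$.
\end{itemize}
Suppose that such an $s$ exists. It is unbalanced at some scale $r\in[\delta^{1.01},\delta)$. Take $\vp$ as in \eqref{test}.

Call $t\in I_s$ \emph{good} if it is regular, $\delta(t)\ge\delta^{1.01}$, and $Y(t)+D(t)\le\delta^{-0.02}$. At almost every irregular time, $D>\ve^{-1}\ge\delta^{-3/2}$. So the times that are not good fill a proportion at most $c_1+\delta^{0.01}$ of $I_s$.

\step2 The cluster persists at good times.
Let $t$ be good. By \eqref{transport}, $\|w(t)-w(s)\|_{H^{-1}}\le C\tau\delta^{-0.005}$. Apply Lemma \ref{lem:cons}(1) at the times $s$ and $t$ with $\ell=\delta^{5/4}$. It gives
\[
\|w(t)-w(s)\|\le C\ell^{-1}\tau\delta^{-0.005}+C\ell\delta^{-0.01}\le C\delta^{1.24},
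\]
and then
\[
\int|w(t)-w(s)|\,\big(|\nabla w(t)|+|\nabla w(s)|\big)\le C\delta^{1.23}.
\]
Since $\ve L\le\delta^{1.23}$, it follows from \eqref{chord} and \eqref{dec3} that
\begin{equation}\label{persist}
\Big|\int(\mu(t)-\mu(s))\zeta\Big|\le C\delta^{1.23}\|\nabla\zeta\|_{L^\infty}.
\end{equation}
Choose a gap radius $r_t\in[\delta^{1.02},\Gamma_1\delta^{1.02}]$ at time $t$. By Lemma \ref{lem:static}, every $r_t$-cluster has nonzero charge. Apply \eqref{persist} to a cutoff of radius $2r_t$ around such a cluster. The right-hand side is small, so some core at time $s$ meets the support of this cutoff. Hence each $a_l(t)$ is within $3r_t\le r/\Gamma$ of some $a_{l'}(s)$.

Next apply \eqref{persist} to a cutoff at scale $r$ around $b_i$. It shows that the total degree in $B(b_i,r)$ is still $q_i$. Since $X^2\le C\delta(Y+D)$ is small, Lemma \ref{lem:force} yields $\Phi(t)\ge\kappa\omega/4$.

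\step3 The fluid cannot support this stress.
At almost every time, $|\Phi|\le C_\omega(1+\delta(Y+D))$. At regular times this is Lemma \ref{lem:force}. At irregular times it holds because $|\Phi|\le C_\omega L$ and $L\le\delta D$.

Let $\chi\in C_c^\infty(s,s+\tau)$ satisfy $0\le\chi\le2/\tau$, $|\chi'|\le C/\tau^2$ and $\int\chi=1$. If $c_1$ and $\delta$ are small, Steps 1 and 2 give
\[
\int\chi\,\Phi\,dt\ge\kappa\omega/8 .
\]
On the other hand, the momentum equation gives
\[
\Phi=\frac d{dt}\int u\cdot\vp-\int\big(u\otimes u-\nu\nabla u-\sigma\big):\nabla\vp .
\]
The field $\vp$ is divergence-free and is supported in a disc of radius $C_\omega\delta$, so $\int\vp=0$. Poincar\'e's inequality on this disc gives $|\int u\cdot\vp|\le C_\omega\delta^3\sqrt D$. The last integral is at most $C_\omega\delta(\|u\|_{L^4}^2+\sqrt D)\le C_\omega\delta(Y+D)$. Therefore
\[
\Big|\int\chi\,\Phi\,dt\Big|\le C_\omega\big(\delta^3\tau^{-1}+\delta\big)\delta^{-0.01}\le C_\omega\delta^{0.49}.
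\]
This is a contradiction for small $\delta$.
\end{proof}

\section{Dissipation of the released energy}\label{sec:cascade}
This section contains the proof of Theorem \ref{thm:bound}. We fix $\omega=\frac12$ and $T$, and constants may now depend on $T$. Put
\[
z(t)=\dist(\cE(t),\kappa L\mathbb Z),\qquad N=\lceil M_0/\kappa\rceil .
\]

\subsection{Evolution of the low frequencies}
For $\lambda\ge1$, let $P_\lambda$ be the projection onto the Fourier modes $n\in\mathbb Z^2$ with $|n|\le\lambda$. Let $Z=(u,j(w_\ell))$. This quantity is continuous in time with values in $L^2$.

\begin{lemma}\label{lem:low}
Let $\ell$ be small and $1\le\lambda\le\ell^{-1/2}$. Then $\|P_\lambda Z(0)\|^2\le C\log\frac1\ell$, and for all $s<t$,
\begin{equation}\label{freeze}
\|P_\lambda(Z(t)-Z(s))\|\le C\int_s^t\Big(\lambda^2Y^{(\ell)}+\lambda\sqrt{Y^{(\ell)}D}\Big)\,d\tau .
\end{equation}
At a regular time with $\lambda\ell Y^{(\ell)}\le1$,
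\begin{equation}\label{split}
\|P_\lambda Z\|^2\le CY^{(\ell)},\qquad Y\le C\Big(\|P_\lambda Z\|^2+\log\frac1\ell+\frac D{\lambda^2}\Big).
\end{equation}
\end{lemma}

\begin{proof}
We have $\|f_\ell\|^2\le C\log\frac1\ell\,\|f\|^2_{L^{2,\infty}}$ and $\|P_\lambda f\|\le2\|f_\ell\|$. So the initial bound follows from \eqref{data}.

Let $\vp=P_\lambda\vp$ be a vector field with $\|\vp\|\le1$. Then
\[
\|\vp\|_{L^\infty}+\|\nabla\vp\|\le C\lambda,\qquad \|\nabla\vp\|_{L^\infty}\le C\lambda^2 .
\]
To estimate $u$ we may take $\vp$ divergence-free. At a regular time, splitting the domain at $\vr=\ell$ gives
\[
\int|U|/\vr\le CY^{(\ell)}+C\ell^{1/2}\|U\|_{L^4}\le CY^{(\ell)}+C\lambda^{-1}\sqrt D .
\]
The momentum equation and \eqref{sbound} then yield
\[
\Big|\frac d{dt}\int u\cdot\vp\Big|\le C\big(\lambda^2Y^{(\ell)}+\lambda\sqrt D\big).
\]
At irregular times the same bound follows from $\int|\nabla Q|^2\le CL=CY$.

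For the current, we mollify \eqref{transport} as in \cite{DL}. This gives
\begin{equation}\label{moll}
\pa_tw_\ell+u_\ell\cdot\nabla w_\ell=F,\qquad |F(x)|\le C\ell^{-2}\int_{B(x,\ell)}\big(|\dot Q|+|\nabla u|\big).
\end{equation}
Indeed, the commutator $u_\ell\cdot\nabla w_\ell-\dv(uw)_\ell$ at $x$ is bounded by $C\ell^{-3}\int_{B(x,\ell)}|u-u_\ell(x)|$, and Poincar\'e's inequality applies. In particular $\|F\|\le C\sqrt D$. From \eqref{moll}, the field $j^\ell=j(w_\ell)$ satisfies
\[
\pa_tj^\ell_i+u_\ell\cdot\nabla j^\ell_i+\pa_iu_\ell\cdot j^\ell=\rho_*^{-2}\big(2F\times\pa_iw_\ell+\pa_i(w_\ell\times F)\big).
\]
Test with $\vp$, and move the derivative onto $\vp$ in the second and the last term. We get
\[
\Big|\frac d{dt}\int j^\ell\cdot\vp\Big|\le C\big(\lambda^2\|u\|\|\nabla w_\ell\|+\lambda\sqrt D\,(1+\|\nabla w_\ell\|)\big).
\]
At all times $\|\nabla w_\ell\|^2\le CY^{(\ell)}$, by Lemma \ref{lem:cons}(1) or by the definition of $Y$. This proves \eqref{freeze}.

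At a regular time, \eqref{chord} and Lemma \ref{lem:cons}(1) give $\|P_\lambda(j-j^\ell)\|\le C\lambda\ell Y^{(\ell)}\le C$. The Fourier coefficients of $V$ are bounded by $C/|n|$, so $\|P_\lambda V\|^2\le C\log\frac1\ell$. By \eqref{dec1},
\[
\|P_\lambda(j^\ell-U)\|^2\le C\log\tfrac1\ell .
\]
Since $\|(1-P_\lambda)(u,U)\|^2\le CD/\lambda^2$, we obtain \eqref{split}.
\end{proof}

\subsection{Improvement of the energy bound}
For a set of times $\cN$, put
\[
[\cN]=\int_{\cN}\big(Y+\sqrt{YD}\big)\,dt .
\]
We say that $\mathrm H(M)$ holds if there is a set $\cN\subset[0,T]$, containing the irregular times, such that
\[
[\cN]\le\exp(-M^{3/4}),\qquad Y+z\le M\quad\text{on }[0,T]\setminus\cN .
\]
The irregular times have $[\,\cdot\,]\le C\ve^{1/2}L^{3/2}$. So $\mathrm H(C_0L)$ holds for a suitable constant $C_0$.

\begin{proposition}\label{prop:improve}
There is $M_1$, independent of $\ve$, such that $\mathrm H(M)$ implies $\mathrm H(M^{0.95})$ whenever $M_1\le M\le C_0L$. The new exceptional set contains the old one.
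\end{proposition}

\begin{proof}
Throughout the proof $M$ is large. Put
\[
m=M^{0.9},\qquad \ell=\exp(-M^{0.8}),\qquad\lambda_i=\exp\big(\tfrac13M^{3/4}-iM^{0.7}\big)\quad(0\le i\le N+1).
\]

\step1 Removing the unbalanced times.
The sets $I_k=\{t\le T:|\cE(t)-\kappa kL|\le M\}$, $0\le k\le N$, are intervals, because $\cE$ is monotone. They cover $[0,T]\setminus\cN$. We have $\int_{I_k}D\le2M$ and $\int_{I_k}Y\le MT+1$. In particular,
\begin{equation}\label{budget}
\int_{[0,T]\setminus\cN}D\,dt\le CM .
\end{equation}
By Proposition \ref{prop:balance}, the times outside $\cN$ with $\delta(t)<\ell$ have measure at most $CM\ell^{0.01}$. Add them to $\cN$, and call the resulting set $\cN'$. Then $[\cN']\le2\exp(-M^{3/4})$. By \eqref{level},
\begin{equation}\label{level2}
\cE=\kappa k_0L+Y+O(M^{0.8})\qquad\text{outside }\cN'.
\end{equation}
For $1\le\lambda\le\lambda_0$, the estimates \eqref{split} hold outside $\cN'$, with $\log\frac1\ell=M^{0.8}$. The contribution of $\cN'$ to \eqref{freeze} is at most $C\lambda_0^2M[\cN']\le1$. Thus
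\begin{equation}\label{freeze2}
\|P_\lambda(Z(t)-Z(s))\|\le1+C\int_{(s,t)\setminus\cN'}\big(\lambda^2M+\lambda\sqrt{MD}\big)\,d\tau .
\end{equation}

\step2 A gap in the values of $Y$.
Let $B$ be a large constant and put $m_i=B^im$. Since $M\le C_0L$, we have $m_{N+1}<\kappa L$. For $0\le i\le N$, let $t_i$ be the first time at which $\cE\le\kappa(N-i)L+m_i$, or $T$ if there is no such time in $[0,T]$. Put $t_{N+1}=T$. Then $0=t_0\le t_1\le\dots\le t_{N+1}$.

Let $t\in(t_i,t_{i+1})\setminus\cN'$, and use \eqref{level2}. If $k_0(t)\ge N-i$, then $Y(t)\le2m_i$, and we call $t$ \emph{cool}. Otherwise $i<N$ and $\cE(t)>\kappa(N-i-1)L+m_{i+1}$. Then $Y(t)\ge\frac12Bm_i$, and we call $t$ \emph{hot}.

By Lemma \ref{lem:low}, there is $C_1$, independent of $B$, such that $\|P_{\lambda_0}Z(0)\|^2\le C_1m_0$, and $\|P_{\lambda_0}Z\|^2\le C_1m_i$ at the cool times of $(t_i,t_{i+1})$.

\step3 The moving cutoff.
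We claim that there is $C_2$, independent of $B$, such that for large $B$
\begin{equation}\label{claim}
\|P_{\lambda_i}Z(t_i)\|^2\le C_1m_i\quad\Longrightarrow\quad\|P_{\lambda_{i+1}}Z(t)\|^2\le C_2m_i\ \text{ for all }t\in[t_i,t_{i+1}].
\end{equation}
Fix $t$, and let $s$ be the supremum of $t_i$ and of the cool times in $(t_i,t]$. By continuity, $\|P_{\lambda_i}Z(s)\|^2\le C_1m_i$. For $\tau\in[s,t]$ the set $E_\tau=(s,\tau)\setminus\cN'$ consists of hot times. Define
\[
a(\tau)=\frac{M|E_\tau|}{\sqrt m},\qquad b(\tau)=\int_{E_\tau}\sqrt{\frac{MD}m},\qquad\Lambda(\tau)=\big(\lambda_i^{-2}+a(\tau)+b(\tau)^2\big)^{-1/2}.
\]
The function $\Lambda$ is continuous and nonincreasing. It satisfies $\Lambda(s)=\lambda_i$, $\Lambda^2a\le1$ and $\Lambda b\le1$.

Consider the times $\tau$ at which $\Lambda(\tau)\ge\lambda_{i+1}$. Apply \eqref{freeze2} on $(s,\tau)$ with $\lambda=\Lambda(\tau)$. This gives
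\begin{equation}\label{front}
\|P_{\Lambda(\tau)}Z(\tau)\|^2\le\big(\sqrt{C_1m_i}+C\sqrt m\big)^2\le C_2m_i .
\end{equation}
If $\tau$ is hot and $B$ is large, \eqref{split} and \eqref{front} force $D(\tau)\ge m\Lambda(\tau)^2$. Hence, for almost every hot $\tau$ in this range,
\[
\frac d{d\tau}\log\Lambda^{-2}=\Lambda^2(a'+2bb')\le\frac{\Lambda^2M}{\sqrt m}+2\Lambda\sqrt{\frac{MD}m}\le\Big(\frac M{m^{3/2}}+\frac{2\sqrt M}m\Big)D\le3M^{-0.35}D .
\]
Almost everywhere on $\cN'$ the derivative vanishes. By \eqref{budget},
\[
\log\big(\lambda_i/\Lambda(\tau)\big)\le CM^{0.65}<M^{0.7}=\log(\lambda_i/\lambda_{i+1}).
\]
So $\Lambda$ never reaches $\lambda_{i+1}$ on $[s,t]$. Now \eqref{front} with $\tau=t$ proves \eqref{claim}.

\step4 Completing the proof.
Fix $B$ as above, with $BC_1\ge C_2$. Applying \eqref{claim} for $i=0,\dots,N$ gives
\[
\|P_{\lambda_{N+1}}Z(t)\|^2\le Cm\qquad\text{for all }t\in[0,T].
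\]
By \eqref{split}, outside $\cN'$ we have $Y\le Cm+CD/\lambda_{N+1}^2$. Add to $\cN'$ the times at which $D>\lambda_{N+1}^2$. By \eqref{budget}, the added set has measure at most $CM\lambda_{N+1}^{-2}$, and its weighted measure is at most $CM^2/\lambda_{N+1}$. The resulting set $\cN''$ therefore satisfies
\[
[\cN'']\le\exp(-\tfrac14M^{3/4})\le\exp\big(-(M^{0.95})^{3/4}\big).
\]
Outside $\cN''$ we have $Y\le Cm$, and $z\le Cm$ by \eqref{level2}. Since $Cm\le M^{0.95}$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Start from $M^{(0)}=C_0L$, and put $M^{(n+1)}=(M^{(n)})^{0.95}$ as long as $M^{(n)}\ge M_1$. Proposition \ref{prop:improve} gives $\mathrm H(M^{(n)})$ for each $n$, with increasing exceptional sets $\cN_n$. Outside $\cN_n$, the quantity in the theorem is at most $CM^{(n)}$. It is at most $CM^{(0)}$ at all times.

Given a large $M<CM^{(0)}$, take the first $n$ with $CM^{(n)}\le M$. Then $M^{(n)}\ge(M/C)^{0.95}$, and hence
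\[
|\cN_n|\le[\cN_n]\le\exp\big(-(M/C)^{0.7125}\big)\le\exp(-M^{2/3}).\qedhere
\]
\end{proof}

On $\cN_{n+1}\setminus\cN_n$ we have $Y\le M^{(n)}$, and $\int D\le CM^{(n)}$ by \eqref{budget}. This set has measure at most $\exp(-(M^{(n+1)})^{3/4})$. The set $\cN_0$ consists of the irregular times. Summing over $n$ with H\"older's inequality, we also obtain
\begin{equation}\label{moments}
\|Y\|_{L^q(0,T)}\le C_q\quad(q<\infty),\qquad\|\sqrt D\|_{L^p(0,T)}\le C_p\quad(p<2).
\end{equation}

\section{Convergence to the Ericksen--Leslie system}\label{sec:limit}
In this section we restore the index $\ve$ and prove Theorems \ref{thm:limit} and \ref{thm:annih}. By a diagonal argument, it suffices to work on a fixed interval $[0,T]$.

\subsection{Compactness and the limit equations}
\step1 The energy levels.
By Helly's theorem, along a subsequence $\cE_\ve/(\kappa L)$ converges pointwise to a nonincreasing function $k$. By Theorem \ref{thm:bound}, $k$ is integer-valued outside its jumps. Let a compact interval in $(0,\infty)$ contain no jump. Theorem \ref{thm:bound} provides times slightly before and slightly after it at which $\cE_\ve-\kappa kL$ is bounded. Statement (1) now follows from \eqref{energy}.

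\step2 Weak limits.
By \eqref{sbound} at regular times, and trivially at the others, every divergence-free $\vp$ satisfies
\begin{equation}\label{equi}
\Big|\int\nabla Q_\ve\odot\nabla Q_\ve:\nabla\vp\Big|\le C\|\nabla\vp\|_{L^\infty}\big(Y_\ve+\sqrt{D_\ve}\big).
\end{equation}
By \eqref{moments}, $\pa_tu_\ve$ and $\pa_tQ_\ve$ are bounded in $L^{3/2}(0,T;H^{-3})$. Passing to a subsequence, $(u_\ve,Q_\ve)\to(u,Q)$ in $C([0,T];H^{-4})$. The weak convergence of $(\nabla u_\ve,H_\ve)$ also follows from \eqref{moments}.

\step3 Convergence at a fixed time.
For $\omega\in(0,\frac12]$ and $\Lambda>1$, let $E_\ve$ be the set of regular times at which $Y_\ve+D_\ve+1/\delta(t)\le\Lambda$. Use \eqref{moments}, and apply Proposition \ref{prop:balance} on the intervals $I_k$ of Section \ref{sec:cascade} with $M=M^{(n)}$ large. We find
\begin{equation}\label{tight}
\lim_{\Lambda\to\infty}\limsup_{\ve\to0}\big|[0,T]\setminus E_\ve\big|=0\qquad\text{for each }\omega .
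\end{equation}
Fix a time $t$ which belongs to $E_\ve$ along some subsequence. Along a further subsequence, the cores converge to distinct points $a_i$, and
\[
\mu_\ve\rightharpoonup\mu=2\pi\sum_id_i\delta_{a_i},\qquad V_\ve\to V=\nabla^\perp G*\mu\ \text{ in }L^{4/3},\qquad (u_\ve,U_\ve)\to(u,U)\ \text{ in }L^4 ,
\]
with $U\in H^1$. By \eqref{dec1}, $Q_\ve(t)$ is bounded in $W^{1,3/2}$ and $j(w_\ve)\to V+U$ in $L^1$. So $Q_\ve(t)\to Q(t)$ in $L^2$, the limit is $\cC$-valued, and $j(w(t))=V+U$. Thus $\mu$ and $U$ are determined by $Q(t)$, and $Q(t)$ is $H^2_{loc}$ away from the points $a_i$.

A small fixed radius is a gap radius for all small $\ve$, and its clusters correspond to the points $a_i$. Lemma \ref{lem:static} gives $d_i\ne0$, and \eqref{level} gives $\sum d_i^2=k(t)$. Also $\sum d_i=0$, since $\mu$ is a curl. By \eqref{tight}, this proves statement (2).

It also shows that $u_\ve(t)$ and $Q_\ve(t)$ converge in $L^2$, and $j(w_\ve(t))$ in $L^1$, in measure with respect to $t$. In view of \eqref{moments}, we obtain strong convergence in space-time. We can therefore pass to the limit in every term of \eqref{BE} except the elastic stress, and in the identity $\rho_*^2\dv j(w_\ve)=w_\ve\times(H_\ve)_w$.

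\step4 The elastic stress.
Keep $t$ and the subsequence of Step 3, and let $\vp$ be smooth and divergence-free. Apply \eqref{delort} after spreading each point mass of $\mu$ uniformly over a small circle. The diagonal terms tend to a multiple of $\dv\vp(a_i)=0$. Hence
\begin{equation}\label{pv}
\begin{aligned}
\mathrm{p.v.}\int\QQ:\nabla\vp={}&2\pi\kappa\sum_{i\ne l}d_id_l\big(\vp(a_i)-\vp(a_l)\big)\cdot\nabla G(a_i-a_l)\\
&+\rho_*^2\int\big(V\otimes U+U\otimes V+U\otimes U\big):\nabla\vp .
\end{aligned}
\end{equation}
Choose a gap radius $r\in[\ve^{3/4},\Gamma_1\ve^{3/4}]$, and a point $b$ in each $r$-cluster. Cutting off the stream function of $\vp-\vp(b)$ gives a divergence-free field $\vp^b$. It is supported in $B(b,2r)$, equals $\vp-\vp(b)$ on $B(b,r)$, and satisfies $|\vp^b|\le Cr$ and $|\nabla\vp^b|\le C$. By \eqref{stress}, its contribution to the stress integral is at most $Cr\|H_\ve\|\sqrt L=o(1)$.

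The field $\vp-\sum_b\vp^b$ is constant near each $r$-cluster. We apply \eqref{dec2} and \eqref{delort} to it. The terms containing $R$ tend to zero. The terms containing $U_\ve$ converge to the second line of \eqref{pv}. Pairs of $r$-clusters with different limits give the first line.

It remains to consider pairs of $r$-clusters with the same limit $a_i$. Group them according to the step at which they merge, along a chain of gap radii from $r$ to a small fixed radius. Each merger contributes
\[
\kappa\,\Xi:\nabla\vp(a_i)+O(1/\Gamma)+o(1).
\]
There are at most $J$ mergers, and $|\Xi|<\omega$ for each of them because $\delta(t)\ge1/\Lambda$. We may assume $\Gamma\ge1/\omega$. So along the subsequence the stress integral differs from \eqref{pv} by at most $C\omega+o(1)$, where $C$ does not depend on $\omega$.

Since $\omega$ is arbitrary, \eqref{tight} shows that the stress integral converges to \eqref{pv} in measure with respect to $t$. By \eqref{equi} and \eqref{moments}, it converges in $L^1(0,T)$. The argument also applies when $\vp$ depends smoothly on $t$. This proves statement (3).

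\subsection{Transport of the defects}
We now prove statement (4). For the limit, put $Y=1+\|u\|^2+\|U\|^2$ and $D=\|\nabla u\|^2+\|H\|^2$. These satisfy \eqref{moments}, and \eqref{moll} holds. Let $\phi$ be a smooth function on $\mathbb C$, supported in $\{|w|\le\rho_*/2\}$, with integral $2\pi$. Put $\mu^\ell=\phi(w_\ell)\det\nabla w_\ell$. Then \eqref{moll} gives
\begin{equation}\label{jac}
\pa_t\mu^\ell+\dv(u_\ell\,\mu^\ell)=\curl\big(\phi(w_\ell)\,F\times\nabla w_\ell\big).
\end{equation}

Fix a time at which statement (2) holds and $U\in H^1$. Outside the set $\{x:\int_{B(x,\ell)}|\nabla w|^2\ge c\}$, Poincar\'e's inequality gives $|w_{\ell'}|>\rho_*/2$ for all $\ell'\le\ell$. Since $|\nabla w|\le C(|V|+|U|)$, this set is covered by at most $CY$ discs of radius $C\ell$. As $|\nabla w_\ell|\le C/\ell$, we get
\[
\|\mu^\ell\|_{L^1}+\|\phi(w_\ell)\nabla w_\ell\|^2\le CY .
\]
If $\ell Y$ is small, merge these discs into disjoint discs of total radius at most $C\ell Y$. On each of them, $\mu^\ell$ and $\mu$ have the same integral, because the maps $w_{\ell'}$ do not vanish on its boundary. In particular $\mu^\ell\rightharpoonup\mu$. Let $O_\ell$ be the $\ell$-neighborhood of these discs. Then
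\[
\|\phi(w_\ell)F\times\nabla w_\ell\|_{L^1}+\Big|\int u_\ell\cdot\nabla\zeta\,d(\mu^\ell-\mu)\Big|\le C_\zeta Y^2\big\||u|+|\nabla u|+|H|\big\|_{L^2(O_\ell)} .
\]
The right-hand side tends to zero with $\ell$. If $\ell Y$ is not small, we use $\|u_\ell\|_{L^\infty}\le C\sqrt Y/\ell$ instead. In both cases the left-hand side is at most $C_\zeta Y^3(1+\sqrt D)$, which is integrable in time. Testing \eqref{jac} with $\zeta$ and using dominated convergence gives statement (4). The proof of Theorem \ref{thm:limit} is complete.\qed

\subsection{Annihilation of a pair}
\begin{proof}[Proof of Theorem \ref{thm:annih}]
Consider any subsequence given by Theorem \ref{thm:limit}. The hypothesis implies $k\le2$. If $k=2$ on an interval $(0,t_1]$ with $t_1\le1$, then $\dist(\cE_\ve,\kappa L\mathbb Z)\ge A$ on this interval for small $\ve$. Theorem \ref{thm:bound}, with $T=1$ and $M=A/2$, gives
\[
t_1\le\exp\big(-(A/2)^{2/3}\big)\le\exp(-\sqrt A).
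\]
The value $k=1$ cannot be taken on an interval, because $\sum d_i=0$ and $\sum d_i^2=1$ are incompatible. Hence $k(t)=0$ for $t>\exp(-\sqrt A)$. By statements (1) and (2) of Theorem \ref{thm:limit}, the energy is then bounded and the limit has no defects. Every sequence $\ve\to0$ has such a subsequence, so the theorem follows.
\end{proof}

\section{Appendix: existence of solutions for fixed $\ve$}
We recall the standard construction, which follows \cite{Wi}, in the planar class. Replace $\psi$ by its Moreau--Yosida approximation $\psi_\gamma$, and let $W_\gamma$ be the corresponding potential. It is coercive for small $\gamma$. In the Galerkin scheme for a planar tensor $Q$ and a divergence-free field $u$, use the molecular field $H=P_n(\Delta Q-\ve^{-2}\nabla W_\gamma(Q))$, and write the elastic force as $-H:\nabla Q$. Since $\sigma:\nabla u=-H:S$, the scheme satisfies the energy law. The Aubin--Lions lemma allows us to let $n\to\infty$.

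By monotonicity of $\nabla\psi_\gamma$,
\[
\|\Delta Q\|^2+\ve^{-4}\|\nabla\psi_\gamma(Q)\|^2\le\|\Delta Q-\ve^{-2}\nabla\psi_\gamma(Q)\|^2 .
\]
So $\Delta Q$ and $\nabla\psi_\gamma(Q)$ are bounded in $L^2_tL^2$, uniformly in $\gamma$. We let $\gamma\to0$, and maximal monotonicity identifies the limit of $\nabla\psi_\gamma(Q)$ with $\nabla\psi(Q)$. In particular, $Q$ is physical almost everywhere.

In two dimensions, $u$ and $\nabla Q$ belong to $L^4_tL^4$. Hence $\pa_tQ\in L^2_tL^2$ and $\pa_tu\in L^2_tH^{-1}$. This gives the continuity in time. The chain rule for convex functionals \cite[Lemme 3.3]{Br} then gives \eqref{energy}.

\end{document}
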